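\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\be}{\mathbf e}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Global smooth rigidity for Anosov diffeomorphisms]{Global smooth rigidity for Anosov diffeomorphisms in dimension three and in codimension one}
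\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conjugacy between two $C^\infty$ Anosov diffeomorphisms of the 3-torus is a $C^\infty$ diffeomorphism if the eigenvalues at corresponding periodic points agree. For codimension one Anosov diffeomorphisms in any dimension $d\ge3$ we obtain the same conclusion from the stable and unstable Jacobians alone, unless both are cohomologous to constants. This exception cannot be removed. Neither result assumes closeness to a linear map, bunching, a dominated splitting or an invariant volume.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{Anosov} if $TM$ is the sum of two invariant subbundles $E^s$ and $E^u$, uniformly contracted by $Df$ and by $Df^{-1}$ respectively. It has \emph{codimension one} if one of them is a line bundle. Passing to $f^{-1}$ if necessary, we always take this bundle to be $E^s$.

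Suppose that a homeomorphism $h$ conjugates two Anosov diffeomorphisms, $h\circ f_1=f_2\circ h$. If $h$ is a diffeomorphism, then $Df_1^n(p)$ and $Df_2^n(h(p))$ are conjugate whenever $f_1^n(p)=p$. This condition is known as matching of \emph{periodic data}, and the rigidity problem asks for a converse. We use two weaker conditions. We say that the \emph{eigenvalues match} if these two linear maps always have the same characteristic polynomial. We say that the \emph{Jacobian periodic data match} if they always have the same stable Jacobian $J^s$ and the same unstable Jacobian $J^u$.

On surfaces the problem was solved by de la Llave, Marco and Moriy\'on \cite{MM,dlL}, and there are counterexamples on $\T^4$ \cite{dlL}. When one of the two maps is a linear automorphism of $\T^3$, it was solved by DeWitt and Gogolev \cite{DG}, building on \cite{GG,KS1,G}; see \cite{W} for linear models in higher dimension. For two non-linear maps of $\T^3$ much less is known. Near an automorphism with real spectrum, Gogolev and Guysinsky \cite{GG} obtained a $C^{1+\text{H\"older}}$ conjugacy, and \cite{DG} extends this to maps with nearly constant periodic data. Near an automorphism with a pair of complex eigenvalues, Gogolev and Rodriguez Hertz \cite{GRH} proved that matching of Jacobian periodic data gives a smooth conjugacy unless the SRB measure has maximal entropy. They also obtained results for generic maps near certain bunched codimension one automorphisms, and in \cite{GRH2} for generic conservative codimension one flows. Marshall Reber and Pavez-Molina \cite{MP} recently settled the remaining local case with complex eigenvalues, assuming full periodic data.

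Here we remove the perturbative hypotheses. We follow the strategy of \cite{GRH}, which is to find smooth functions on unstable leaves that remain smooth after composition with $h^{-1}$. In \cite{GRH} these come from the periodic cycle functionals of Katok and Kononenko \cite{KK}, and bunching serves to make them $C^1$. In general they are only H\"older. However, at every dynamical scale they are smooth up to an error of the size of the stable contraction. In codimension one the sum of these errors over a leaf is controlled by the identity $\int_M Jf^n=\vol(M)$, where $J$ is the full Jacobian. This turns out to be an adequate substitute for differentiability.

\subsection{Results in dimension 3}

\begin{theorem}\label{thm_3}
Let $f_1$ and $f_2$ be $C^\infty$ Anosov diffeomorphisms of $\T^3$, conjugate by a homeomorphism $h$. If the eigenvalues match, then $h$ is a $C^\infty$ diffeomorphism.
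\end{theorem}

This answers the question, asked in \cite{MP}, whether every Anosov diffeomorphism of $\T^3$ is $C^\infty$ periodic data rigid. It includes the local problems posed in \cite{G} and in \cite[Problem 1.6]{GRH}. It also shows that a $C^1$ diffeomorphism conjugating $f_1$ to $f_2$ is automatically $C^\infty$.

\subsection{Results in codimension one}

An \emph{almost coboundary} over $f$ is a function of the form $u-u\circ f+c$, with $u$ continuous and $c$ constant.

\begin{theorem}\label{thm_jac}
Let $f_i\colon M_i\to M_i$, $i=1,2$, be $C^\infty$ codimension one Anosov diffeomorphisms in dimension $d\ge3$, conjugate by a homeomorphism $h$. If the Jacobian periodic data match, then either $h$ is a $C^\infty$ diffeomorphism, or both $\log J^sf_1$ and $\log J^uf_1$ are almost coboundaries.
\end{theorem}

\begin{remarks}
(1) For $C^\infty$ maps this contains Theorems 1.1, 1.5 and 1.7 of \cite{GRH}. The exceptional case is smaller than in the first of these, and the $C^{1+\eps}$ conclusion of the last becomes $C^\infty$.

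(2) The exception is needed near every codimension one automorphism $L$ of $\T^d$, $d\ge3$. Let $g$ be a diffeomorphism $C^1$ close to the identity which fixes $0$ and preserves each unstable leaf of $L$ together with its Euclidean volume. Then $L$ and $L\circ g$ have matching Jacobian periodic data, and $g$ can be chosen so that their traces at $0$ differ.

(3) The local theorems of \cite{GRH,MP} for complex eigenvalues hold in class $C^r$, $r\ge2$. Our proofs use many derivatives, and we make no claim in low regularity.
\end{remarks}

Theorem~\ref{thm_jac} follows from a global version of \cite[Theorem 1.2]{GRH}. Call a function \emph{admissible} if it is Lipschitz on $M$ and uniformly $C^\infty$ along unstable leaves.

\begin{theorem}\label{thm_pot}
Let $f_1$ and $f_2$ be $C^\infty$ codimension one Anosov diffeomorphisms in dimension $d\ge3$, conjugate by $h$. Let $\phi_i\colon M_i\to\R$ be admissible functions such that $\phi_1-\phi_2\circ h=u-u\circ f_1$ for a continuous $u$. If $\phi_1$ is not an almost coboundary, then $h$ and $h^{-1}$ are uniformly $C^\infty$ along unstable leaves.
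\end{theorem}

\begin{corollary}\label{cor}
For $f_1$, $f_2$ and $h$ as in Theorem~\ref{thm_pot}, each of the following conditions implies that $h$ is a $C^\infty$ diffeomorphism:
\begin{enumerate}
\item the stable Jacobians match at periodic points, and $\log J^sf_1$ is not an almost coboundary;
\item the full Jacobians match at periodic points, and $f_1$ preserves no smooth volume.
\end{enumerate}
\end{corollary}

We handle the exceptional case of Theorem~\ref{thm_jac} only when $d=3$. The following remains open.

\begin{problem}
Does Theorem~\ref{thm_3} hold for codimension one Anosov diffeomorphisms in dimension $d\ge4$ when $\log J^sf_1$ and $\log J^uf_1$ are almost coboundaries?
\end{problem}

\subsection{Organization}
Section~\ref{sec_prelim} introduces the class of tame functions, which contains the periodic cycle functionals. We show how to extract smooth functions from them at a periodic point, and that smoothness of $h$ spreads from one piece of an unstable leaf to all leaves. Section~\ref{sec_codim} proves the codimension one results by a degree argument. Section~\ref{sec_3} proves Theorem~\ref{thm_3}.

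\section{Preliminaries}\label{sec_prelim}

\subsection{The linear model}\label{sec_model}
Let $m=d-1\ge2$. By the theorem of Franks and Newhouse \cite{F,N}, there are a hyperbolic automorphism $L$ of $\T^d$ and conjugacies $H_i$ from $f_i$ to $L$. They are bi-H\"older, and we may take $H_1=H_2\circ h$. We use them to identify $M_1$ and $M_2$ with $\T^d$. Thus $f_1$ and $f_2$ are the same map $L$, viewed in two smooth structures, and $h$ is the identity. The letter $f$ stands for either map with its smooth structure. A function on an open subset of an unstable leaf is \emph{matching} if it is $C^\infty$ for both $f_1$ and $f_2$.

Let $V$ be the unstable subspace of $L$, let $L\be=\sigma\be$ with $|\sigma|<1$, and put $\mu=1/|\sigma|=|\det L|_V|$. Then $W^u(z)=z+V$, and the stable holonomies are the translations
$$T_tz=z+t\be,\qquad f\circ T_t=T_{\sigma t}\circ f .$$
Every rational factor of the characteristic polynomial of a power of $L$ has a root inside the unit circle, so this polynomial is irreducible. Hence every non-zero $L$-invariant subspace of $\R^d$ defines a minimal foliation of $\T^d$. In particular every orbit of $T_t$ meets every open subset of every unstable leaf, and $\Gamma=V\cap(\Z^d+\R\be)$ is dense in $V$. We call $t$ a \emph{return time} if $T_t$ is the translation by an element of $\Gamma$. Since $L^{-1}$ contracts $V$, a closed subgroup $V_0\subset V$ with $LV_0=V_0$ is a linear subspace.

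Fix adapted smooth metrics, and a number $\theta<1$ strictly larger than the norms of $Df_i|_{E^s}$ and $Df_i^{-1}|_{E^u}$. From now on $D$ denotes the derivative along unstable leaves and $\vol$ the volume on these leaves. For each $k\ge1$ we have $D^kf^{-n}=O(\theta^n)$. Put
$$s_n=J^sf^n,\qquad J^u_n=J^uf^n,\qquad J_n=s_nJ^u_n\asymp Jf^n .$$
The functions $J_n$ have bounded distortion along local stable leaves, and local stable holonomies have bounded Jacobians. Since $\int_MJf^n$ does not depend on $n$, every bounded subset $O$ of an unstable leaf satisfies
\begin{equation}\label{eq_mass}
\sup_{n\ge0}\int_OJ_n\,d\vol<\infty .
\end{equation}

Let $B\subset V$ be the closed unit ball of a Euclidean norm contracted by $L^{-1}$, and let $B^+$ be a larger ball with $L^{-1}B^+\subset\operatorname{int}B$. We call $B(z)=z+B$ a \emph{plaque} and $B_n(z)=z+L^{-n}B$ a \emph{cylinder}. On $B_n(z)$, Birkhoff sums of length at most $n$ of a H\"older function have bounded oscillation, and $\vol B_n(z)\asymp 1/J^u_n(z)$. Local unstable manifolds vary continuously in the $C^\infty$ topology, so the Arzel\`a--Ascoli theorem applies to functions on varying plaques.

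We will often use the interpolation inequality
\begin{equation}\label{eq_int}
\|u\|_{C^j(O')}\le C\|u\|_{C^\alpha(O)}^{1-\tau}\|u\|_{C^k(O)}^{\tau},\qquad \tau=\frac{j-\alpha}{k-\alpha},\quad 0\le\alpha<1\le j\le k,
\end{equation}
where $O$ contains a neighborhood of $O'$ of fixed size in a leaf. Together with the chain rule it gives, for every $\delta>0$ and all sufficiently large $k$,
\begin{equation}\label{eq_LY}
\|u\circ f^{-1}\|_{C^k(fz+B^+)}\le\delta\|u\|_{C^k(B(z))}+C_{k,\delta}\|u\|_{C^0(B(z))} .
\end{equation}
Indeed, the term containing $D^ku$ carries a factor $\theta^k$. The same inequality holds for tensor fields, and on a product of two plaques.

\subsection{Periodic cycle functionals}
For a H\"older function $\phi$ and $v\in V$ let
$$c^s(z,t)=\sum_{n\ge0}\bigl(\phi(L^nz)-\phi(L^nT_tz)\bigr),\qquad c^u(z,v)=\sum_{n<0}\bigl(\phi(L^n(z+v))-\phi(L^nz)\bigr).$$
The simple periodic cycle functional of \cite{GRH} is
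$$\rho^\phi(z;v,t)=c^s(z,t)+c^u(T_tz,v)-c^s(z+v,t)-c^u(z,v).$$
It is the sum over $n\in\Z$ of the alternating sums of $\phi\circ L^n$ over the vertices of a parallelogram. So it is continuous, has zero Lebesgue mean in $z$, and vanishes when $\phi$ is an almost coboundary. It is an additive cocycle in $v$ and in $t$, and $\rho^\phi(Lz;Lv,\sigma t)=\rho^\phi(z;v,t)$.

\begin{lemma}\label{lem_sep}
If $\rho^\phi(z;v,t)=0$ for one point $z$, one vector $v\ne0$ and all $t$, then $\phi$ is an almost coboundary.
\end{lemma}

\begin{proof}
Write $\rho=\rho^\phi$. By the cocycle property in $t$, the same vanishing holds along the dense $T$-orbit of $z$, hence everywhere. So $V_0=\{v:\rho(\cdot\,;v,\cdot)\equiv0\}$ is a non-zero closed $L$-invariant subgroup. It is therefore a subspace, and is dense in $\T^d$. For $v\in V_0$ and $v'\in V$,
$$\rho(z+v;v',t)-\rho(z;v',t)=\rho(z+v';v,t)-\rho(z;v,t)=0 .$$
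Thus $\rho(z;v',t)$ does not depend on $z$. It has zero mean, so $\rho\equiv0$.

We finish as in \cite[Proposition 2.4]{GRH}. Since $\rho\equiv0$, the cocycles $c^s$ and $c^u$ combine into a continuous cocycle $c(z,w)$ for the action of $\R^d$ on $\T^d$. It satisfies $c(Lz,Lw)-c(z,w)=\phi(z+w)-\phi(z)$. The restriction of $c(0,\cdot)$ to $\Z^d$ is an $L$-invariant homomorphism, hence zero. So $u=c(0,\cdot)$ descends to $\T^d$, and $u\circ L-u=\phi-\phi(0)$.
\end{proof}

\subsection{Tame functions}
A continuous function $g$ on an open subset $O$ of an unstable leaf is \emph{tame} for $f$ if on every $O'\Subset O$ there are $C^\infty$ functions $g_n$, called \emph{approximants}, such that
$$|g-g_n|\le Cs_n\ \text{ on }O',\qquad |D^k(g_n\circ f^{-n})|\le C_k\ \text{ on }f^n(O')\quad\text{for all }k\ge1 ,$$
with constants independent of $n$. It is enough to find $g_n$ for large $n$.

Apply \eqref{eq_int} to $(g_{n+1}-g_n)\circ f^{-n}$ on the plaque $B(f^nz)$. For all $k\ge0$ and $\eps>0$, uniformly on compact subsets of $O'$, we get
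\begin{equation}\label{eq_inc}
\bigl|D^k\bigl((g_{n+1}-g_n)\circ f^{-n}\bigr)(f^nz)\bigr|\le C_{k,\eps}\,s_n(z)e^{\eps n}.
\end{equation}
Writing $g_n$ as a telescoping sum, we deduce that
\begin{equation}\label{eq_der}
|D(g_n\circ f^{-n})(f^nz)|\le C\theta^n .
\end{equation}

Smooth functions are tame, and so is any smooth function of finitely many tame functions. To obtain more examples, fix a smooth one-dimensional foliation transverse to $E^u$. For $|t|\le t_0$, with $t_0$ small, let $\pi_tz$ be the point where its local leaf through $z$ meets $W^u_{loc}(T_tz)$. On unstable leaves the maps $\pi_t$ are local diffeomorphisms. They and their local inverses are uniformly $C^\infty$, and $d(\pi_tz,T_tz)\le Cd(z,T_tz)$. When $|\sigma^nt|\le t_0$ put
$$T_{t,n}=f^{-n}\circ\pi_{\sigma^nt}\circ f^n .$$
Then $d(f^nT_{t,n}z,f^nT_tz)\le C_ts_n(z)$. Since also $s_n\circ T_t\asymp s_n$, it follows that \emph{if $g$ is tame, then $g\circ T_t$ is tame, with approximants $g_n\circ T_{t,n}$.}

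\begin{lemma}\label{lem_tame}
If $\phi$ is admissible for $f$, then the functions $\rho_t=\rho^\phi(0;\cdot\,,t)$ are tame on $W^u(0)=V$.
\end{lemma}

\begin{proof}
The function $u_b(\zeta)=c^u(b,\zeta-b)$ on $W^u(b)$ has bounded derivatives of each order $k\ge1$, uniformly in $b$. With $t_n=\sigma^nt$, the invariance of $\rho^\phi$ gives
$$\rho_t(z)=c^s(0,t_n)+u_{t_n\be}(T_{t_n}f^nz)-u_0(f^nz)-c^s(f^nz,t_n).$$
The last term is $O(s_n(z))$ because $\phi$ is Lipschitz. We obtain approximants by dropping it and replacing $T_{t_n}$ with $\pi_{t_n}$.
\end{proof}

\subsection{Expansion at a periodic point}\label{sec_exp}
Let $p$ be a periodic point. After passing to an iterate, we may assume that it is fixed. By Sternberg's theorem \cite{St}, the leaf $W^u(p)$ has global $C^\infty$ \emph{normal coordinates}, centered at $p$, in which $f$ is a polynomial map containing only resonant terms. Give each coordinate a weight equal to its Lyapunov exponent. The operator $\cU u=u\circ f^{-1}$ preserves the space of weighted homogeneous polynomials of each weight $w$, and its eigenvalues there have modulus $e^{-w}$.

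Let $\chi$ be larger than all unstable exponents at $p$ and different from all weights. Let $\cP$ be the span of the monomials of weight less than $\chi$, and let $\Pi u\in\cP$ be the corresponding part of the Taylor series of $u$ at $p$. Then $\Pi$ commutes with $\cU$, and for large $k$ Taylor's formula gives
\begin{equation}\label{eq_split}
\|\cU^n(1-\Pi)u\|_{C^1(B(p))}\le Ce^{-\chi n}\|u\|_{C^k(B(p))},\qquad \|\cU^{-n}|_\cP\|\le Ce^{\chi n}.
\end{equation}
We let $\cU$ act on 1-forms by pull-back. Call a function or 1-form $u$ near $p$ \emph{negligible} if $\|\cU^nu\|_{C^0(B(p))}=O(e^{-\chi n})$. We note:
\begin{itemize}
\item[($*$)] A finite-dimensional $\cU$-invariant space of continuous functions or 1-forms on $W^u(p)$, on which all eigenvalues of $\cU$ have modulus greater than $e^{-\chi}$, has no non-zero negligible element.
\end{itemize}
This holds because the supremum over $p+L^NB$ is a norm on such a space for large $N$.

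\begin{lemma}\label{lem_exp}
Suppose that $\chi$ is smaller than the absolute value of the stable exponent at $p$. If $g$ is tame near $p$, then there is $Q\in\cP$ such that $g-Q$ is negligible and $DQ(p)=\lim Dg_n(p)$.
\end{lemma}

\begin{proof}
Put $u_j=\cU^j(g_{j+1}-g_j)$. By \eqref{eq_inc} there are $\kappa>\chi$ and $j_0$ such that $\|u_j\|_{C^k(B(p))}\le Ce^{-\kappa j}$ for $j\ge j_0$. By \eqref{eq_split}, the differences $\Pi g_{j+1}-\Pi g_j=\cU^{-j}\Pi u_j$ are summable, so $Q=\lim\Pi g_j$ exists. Since $\cP$ contains the coordinates, $DQ(p)=\lim Dg_j(p)$. Finally,
$$\cU^n(g-Q)=\cU^n(g-g_n)+\cU^n(1-\Pi)g_{j_0}+\sum_{j_0\le j<n}\cU^{n-j}(1-\Pi)u_j-\sum_{j\ge n}\cU^{n-j}\Pi u_j .$$
On $B(p)$, the first term is $O(e^{-\chi n})$ in $C^0$, and the other three are $O(e^{-\chi n})$ in $C^1$.
\end{proof}

Call a periodic point \emph{good} if all its unstable exponents, for $f_1$ and for $f_2$, are smaller than the absolute values of both its stable exponents.

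\begin{corollary}\label{cor_smooth}
Let $g$ be tame for both $f_1$ and $f_2$ near a good periodic point $p$, and let $g_n$ be its approximants for $f_1$. Then there is a matching function $Q$ on $W^u(p)$ with $DQ(p)=\lim Dg_n(p)$ in the smooth structure of $f_1$.
\end{corollary}

\begin{proof}
One number $\chi$ serves both maps, and Lemma~\ref{lem_exp} gives $Q_i\in\cP_i$ for $i=1,2$. The difference $Q_1-Q_2\in\cP_1+\cP_2$ is negligible, so it vanishes by ($*$).
\end{proof}

\subsection{A bootstrap argument}
De la Llave \cite{dlL} observed that a conjugacy with sufficiently many derivatives is $C^\infty$. The same contraction of high derivatives gives an a priori estimate.

\begin{proposition}\label{prop_boot}
If $h$ or $h^{-1}$ is $C^\infty$ on a non-empty open subset of one unstable leaf, then both are uniformly $C^\infty$ along all unstable leaves.
\end{proposition}

\begin{proof}
By symmetry, assume that $h$ is smooth on such a set. Embed $M_2$ in some $\R^N$, and extend $f_2$ to a smooth compactly supported map $F$ of $\R^N$. Then $h=F\circ h\circ f_1^{-1}$.

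Take $R$ so large that $L^{-1}((R+n+1)B)+B\subset(R+n)B$ for all $n\ge0$. By iterating the given open set, we find $z$ such that $h$ is smooth near $z+RB$. Then $h$ is smooth near each $O_n=L^nz+(R+n)B$. Let $A_n=1+\|h\|_{C^k(O_n)}$, and let $\alpha\in(0,1)$ be a H\"older exponent of $h$. By \eqref{eq_int},
$$|D^jh|\le CA_n^{(j-\alpha)/(k-\alpha)}\quad\text{on }f_1^{-1}(O_{n+1}),\qquad 1\le j\le k .$$

Differentiate $F\circ h\circ f_1^{-1}$ up to $k$ times. The only term containing $D^kh$ is at most $\theta^k\|F\|_{C^1}A_n$. Every other term is bounded by a constant times a product $|D^{j_1}h|\cdots|D^{j_l}h|$ with $\sum j_i\le k$, where $l\ge2$ or $\sum j_i<k$. In both cases $\sum(j_i-\alpha)<k-\alpha$. So for each large $k$ there is $\delta>0$ with
$$A_{n+1}\le\tfrac12A_n+CA_n^{1-\delta},$$
and $A_n$ is bounded. By minimality every plaque is a limit of plaques contained in the sets $O_n$. Hence $h$ is uniformly $C^\infty$ along unstable leaves.

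By Sard's theorem the restriction of $h$ to a leaf has a regular point. So $h^{-1}$ is smooth on an open subset of a leaf, and the same argument applies to it.
\end{proof}

\section{Proofs of results in codimension one}\label{sec_codim}

\subsection{Theorem~\ref{thm_pot} implies Theorem~\ref{thm_jac} and Corollary~\ref{cor}}\label{sec_implies}
We use two classical facts. First, since $\dim E^s=1$, matching of the stable Jacobians at periodic points implies that $h^{\pm1}$ are uniformly $C^\infty$ along stable leaves (\cite{dlL}; see also \cite[Section 3.1]{GRH}). Second, a map which is uniformly $C^\infty$ along both the stable and the unstable foliation is $C^\infty$ \cite{J}.

In codimension one the bundle $E^u$ is $C^1$ \cite{HP}, so $\log J^uf$ is admissible. So are $\log Jf$ and $\log Jf-\log J^uf$, and the latter is cohomologous to $\log J^sf$. By the Livshits theorem, matching at periodic points gives the cohomological relation required in Theorem~\ref{thm_pot}. This proves Theorem~\ref{thm_jac} and Corollary~\ref{cor}(1).

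For Corollary~\ref{cor}(2), suppose that $\log Jf_1$ is an almost coboundary. Its constant is then zero, because $\int_MJf_1^n$ does not depend on $n$, and the smooth Livshits theorem gives an invariant smooth volume. This is excluded, so Theorem~\ref{thm_pot} applies to $\log Jf_i$. Consequently the unstable Jacobians match, hence so do the stable ones, and $h$ is a $C^\infty$ diffeomorphism.

\subsection{Outline of the proof of Theorem~\ref{thm_pot}}
By Corollary~\ref{cor_smooth} and Proposition~\ref{prop_boot}, we need $m$ functions, tame for both maps, whose approximate differentials at a good periodic point are independent. We first show that a tame map to $\R^m$ has an integrable Jacobian determinant, and that the resulting measure is a topological invariant. Periodic cycle functionals separate points, so they produce a non-zero measure of this kind. It follows that $f_1$ and $f_2$ have the same SRB measure, which yields a good periodic point. The last step moves the non-vanishing of the determinant from a typical point to this periodic point.

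\subsection{The Jacobian of a tame map}
Orient the leaf $W^u(0)=V$. Let $G=(g^1,\dots,g^m)$ be a tame map on this leaf with compact support. After multiplying by a smooth cut-off function, we may assume that the approximants $G_n$ have a common compact support.

By \eqref{eq_inc} and \eqref{eq_der}, the derivatives of $G_n\circ f^{-n}$ and $G_{n+1}\circ f^{-n}$ at $f^nz$ have norm $O(\theta^n)$ and differ by $O(s_n(z)e^{\eps n})$. Since $m\ge2$, their determinants differ by $O(\theta^ns_n(z)e^{\eps n})$. Multiplying by $J^u_n(z)$ gives
\begin{equation}\label{eq_det}
|\det DG_{n+1}-\det DG_n|\le C_\eps\,\theta^ne^{\eps n}J_n .
\end{equation}
By \eqref{eq_mass}, the functions $\det DG_n$ converge in $L^1(\vol)$ and almost everywhere. Denote the limit by $\Delta_G$.

Let $g^0$ be another tame function with compact support. The map $\hat G=(g^0,G)$ extends continuously to the sphere $V\cup\{\infty\}$. Let $w(y)$ be its winding number around a point $y\in\R^{m+1}$ outside its image.

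\begin{lemma}\label{lem_wind}
The image of $\hat G$ has measure zero, $w$ is integrable, and
$$\int g^0\Delta_G\,d\vol=\int_{\R^{m+1}}w(y)\,dy .$$
\end{lemma}

\begin{proof}
Cover the support of $\hat G$ by cylinders $B_n(z_l)$, with multiplicity bounded independently of $n$. By \eqref{eq_mass}, $\sum_ls_n(z_l)\le C$. By \eqref{eq_der}, the set $\hat G(B_n(z_l))$ lies within $Cs_n(z_l)$ of the image of a plaque under a $C\theta^n$-Lipschitz map. So it is covered by $O((\theta^n/s_n(z_l))^m)$ balls of radius $Cs_n(z_l)$, and its measure is $O(\theta^{mn}s_n(z_l))$. Summing over $l$ and letting $n\to\infty$ proves the first claim.

Let $w_n$ be the winding number of the smooth map $\hat G_n$. Stokes' formula gives $\int g_n^0\det DG_n\,d\vol=\int w_n$. All $m\times m$ minors of $D\hat G_n$ are bounded in $L^1$, so the areas of the maps $\hat G_n$ are bounded. By the isoperimetric inequality, the functions $w_n$ are bounded in $L^{(m+1)/m}$. They have a common bounded support, and they converge pointwise to $w$ off the image of $\hat G$. Hence they converge to $w$ in $L^1$, and we can pass to the limit in Stokes' formula.
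\end{proof}

\subsection{Existence of a good periodic point}
Now assume the hypotheses of Theorem~\ref{thm_pot}. Then $\rho^{\phi_1}=\rho^{\phi_2}$. So the functions $\rho_t$ of Lemma~\ref{lem_tame} are tame for both maps, and by Lemma~\ref{lem_sep} they separate the points of $V$. By the Stone--Weierstrass theorem, every continuous function on a compact subset of $V$ is a uniform limit of functions tame for both maps.

Take a ball $O$ in a smooth chart of $V$ for $f_1$. Let $\cA$ be the set of functions with compact support in $O$ which are tame for both maps. Approximate the coordinate map on $\overline O$ as above, and compose with elements of $C_c^\infty(O)$. This shows that $\cA$ is uniformly dense in $C_c(O)$.

Choose $G\in\cA^m$ close to the coordinate map on a smaller closed ball. By degree theory, the images of its $f_1$-approximants $G_n$ contain a fixed ball for all large $n$. So $\int|\det DG_n|\,d\vol$ is bounded away from zero, and $\Delta_G\ne0$ in $L^1$.

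The right-hand side in Lemma~\ref{lem_wind} does not involve a smooth structure. Letting $g^0$ range over $\cA$, we see that the non-zero signed measure $\Delta_G\vol$ is the same for $f_1$ and for $f_2$. Hence the two leaf volumes are not mutually singular. For each map, almost every point of the leaf is forward generic for its SRB measure. Therefore $f_1$ and $f_2$ have the same SRB measure $\nu$. The functions $-\log J^uf_i$ have zero pressure and the same equilibrium state, so they are cohomologous \cite{B}.

By \eqref{eq_mass}, for every $\eps>0$ and either map,
\begin{equation}\label{eq_typ}
\sup_ne^{-\eps n}J_n(z)<\infty\quad\text{for $\vol$-almost every $z$}.
\end{equation}
Thus $\int\log Jf_i\,d\nu\le0$ for $i=1,2$. Fix $\eps>0$ with $\tau=\theta e^{2\eps}<1$. Periodic measures are dense among invariant measures \cite{Si}, so there is a periodic point $p$ with $J_n(p)=O(e^{\eps n})$ for both maps.

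The sum $S$ of the unstable exponents at $p$ is the same for $f_1$ and $f_2$. Since $m\ge2$, each unstable exponent is at most $S+\log\theta$. Both stable exponents have absolute value at least $S-\eps$. So $p$ is good.

\subsection{End of the proof of Theorem~\ref{thm_pot}}
We work with $f=f_1$. Choose $z$ satisfying \eqref{eq_typ} with $\Delta_G(z)\ne0$. By minimality there is $R$ such that every plaque meets the segment $\{T_tp:|t|\le R\}$. For each multiple $j$ of the period of $p$, choose $z_j\in B_j(z)$ with $f^jz_j$ on this segment.

The orbit of $z_j$ follows that of $z$ until time $j$, and that of $p$ afterwards. So $J_l\le Ce^{\eps l}$ on $B_n(z_j)$ for all $l\le n$, with $C$ independent of $j$, $l$ and $n$. By \eqref{eq_det},
$$|\det DG_n-\det DG_l|\le C\tau^l\quad\text{on }B_n(z_j),\qquad l\le n .$$
Fix $l$ large, and then $j$ large. Since $\det DG_l$ is continuous and $z_j\to z$, we obtain $|\det DG_n|\ge\frac12|\Delta_G(z)|$ on $B_n(z_j)$ for all large $n$.

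Write $z_j=T_tp$. The map $G\circ T_t$ is tame near $p$ for both $f_1$ and $f_2$, with $f_1$-approximants $G_n\circ T_{t,n}$. For large $n$ we have $T_{t,n}p\in B_n(z_j)$ and
$$|\det DT_{t,n}(p)|\asymp J^u_n(p)/J^u_n(T_{t,n}p)\asymp1 .$$
Hence $\det D(G_n\circ T_{t,n})(p)$ is bounded away from zero. Corollary~\ref{cor_smooth} gives a matching map $Q\colon W^u(p)\to\R^m$ which is a chart for $f_1$ near $p$. As $Q$ is also smooth for $f_2$, the map $h^{-1}$ is smooth on a neighborhood of $p$ in $W^u(p)$. Proposition~\ref{prop_boot} completes the proof. \qed

\section{Proof of Theorem~\ref{thm_3}}\label{sec_3}

\subsection{The setting}
Let $d=3$ and $m=2$. We assume that the eigenvalues match and that $h$ is not a $C^\infty$ diffeomorphism, and we derive a contradiction. These assumptions persist under taking iterates. In particular we may assume that the real eigenvalues of $L$ are positive.

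By Theorem~\ref{thm_jac}, the functions $\log J^sf$ and $\log J^uf$ are almost coboundaries. The pressures of $\log J^sf$ and $-\log J^uf$ vanish, and the topological entropy is $\log\mu$. Therefore
\begin{equation}\label{eq_const}
s_n\asymp\mu^{-n},\qquad J^u_n\asymp\mu^n,\qquad\|Df^n\|\le C(\theta\mu)^n .
\end{equation}
So every periodic point is good. By \eqref{eq_inc}, tame functions are now $C^1$, and their approximants converge in $C^1$. The Livshits theorem gives a continuous area form $\Omega$ on $E^u$, smooth along leaves, with $f^*\Omega=\mu\Omega$.

We also have $d(z,T_tz)\le C|t|$. For $|t|\le t_0$, the uniformly smooth maps $f^{-1}\circ\pi_{\sigma^{n+1}t}\circ f$ and $\pi_{\sigma^nt}$ are thus $O(|t|\mu^{-n})$ apart. By \eqref{eq_int} and \eqref{eq_const}, for every $\beta<1$ the derivatives $DT_{t,n+1}$ and $DT_{t,n}$ differ, in charts, by $O(|t|^\beta(\theta\mu^{1-\beta})^n)$. This is summable when $\beta$ is close to $1$. Hence $T_t$ is $C^1$ on unstable leaves, and
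\begin{equation}\label{eq_hol}
d(T_tz,\pi_tz)+\|DT_t(z)-D\pi_t(z)\|\le C_\beta|t|^\beta\qquad\text{for all }\beta<1 .
\end{equation}
The convergence is exponential, while the H\"older norms of $DT_{t,n}(z)$ in $(z,t)$ grow at most exponentially. So $DT_t(z)$ is H\"older in $(z,t)$. Letting $n\to\infty$ in $T_t=f^{-n}\circ T_{\sigma^nt}\circ f^n$ shows that $T_t$ preserves $\Omega$.

The plan is as follows. We first show that there are no non-constant matching functions at all. We then use the eigenvalues to identify the two unstable derivative cocycles, either on a line field or on the whole of $E^u$. Finally we rule out each of these two cases.

\subsection{Absence of matching functions}
We use the theorem of DeWitt and Gogolev \cite[Theorem 1.1]{DG}: a $C^\infty$ Anosov diffeomorphism of $\T^3$ with the same periodic data as its linear model is $C^\infty$ conjugate to it.

\begin{lemma}\label{lem_lin}
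Let $\lambda$ be a real eigenvalue of $L$. Then $f$ has no continuous invariant line field $F\subset E^u$ whose exponent is $\log\lambda$ at every periodic point.
\end{lemma}

\begin{proof}
Suppose that $F$ exists. Then $L$ has three distinct real eigenvalues. By \eqref{eq_const}, at a point of period $n$ the eigenvalues of $f^n$ are real and have the same moduli as those of $L^n$. Lift to the cover $\R^3/2\Z^3$, where $F$ is orientable, and square the maps. All these eigenvalues become positive, so $f$ has the periodic data of its linear model. The same holds for the other map, since the eigenvalues match and are simple.

By the theorem just quoted, both maps are now smoothly conjugate to the linear model. Two conjugacies to a hyperbolic automorphism differ by an affine map. So $H_1$, $H_2$ and $h$ are $C^\infty$ diffeomorphisms, a contradiction.
\end{proof}

\begin{lemma}\label{lem_span}
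Let $\xi$ be a function on an open subset of an unstable leaf which is smooth for $f$ and not locally constant. Then, at every point $z$, the differentials of those functions $\xi\circ f^n\circ T_t$, $n\in\Z$, $t\in\R$, which are defined near $z$ span $E^u(z)^*$.
\end{lemma}

\begin{proof}
The dimension of the span is $T$-invariant and lower semicontinuous along unstable leaves. By minimality it is constant, and it is not zero. Suppose that it equals one. The common kernel $F$ is then a H\"older line field, invariant under $f$ and all $T_t$. In each unstable leaf it is tangent to a foliation locally defined by $C^1$ submersions.

On $W^u(0)=V$ this foliation is invariant under translations by $\Gamma$, hence under all translations. Its leaf through $0$ is a path-connected subgroup, so it is a line $V_0$, and $LV_0=V_0$. By $T$-invariance, all leaves of the foliation are lines $z+V_0$.

Let $\psi$ be the logarithm of the norm of $Df$ on $E^u/F$. Consider a parallelogram with sides $v\in V_0$ and $t\be$. Choose non-zero vectors of $E^u/F$ at its vertices, related by $DT_t$ and by the holonomy along $V_0$. This is possible because the two commute. Under forward iteration, the ratio of the lengths of the two vectors on each stable side tends to $1$. Under backward iteration the same holds for the other two sides. So the series for $\rho^\psi(z;v,t)$ telescopes to zero, and $\psi$ is an almost coboundary by Lemma~\ref{lem_sep}.

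Choose a continuous norm on $E^u/F$ which $Df$ multiplies by a constant $c$. The same iteration shows that both holonomies are isometries for it. Transverse length therefore defines a $\Gamma$-invariant locally finite measure on $V/V_0$, which must be a multiple of Lebesgue measure. So $c$ is the eigenvalue of $L$ on $V/V_0$. By \eqref{eq_const}, the exponent along $F$ is $\log(\mu/c)$ at every periodic point. As $\mu/c$ is the eigenvalue of $L$ on $V_0$, this contradicts Lemma~\ref{lem_lin}.
\end{proof}

\begin{corollary}\label{cor_nm}
Every matching function is locally constant.
\end{corollary}

\begin{proof}
If $\xi$ is matching, then the functions $\xi\circ f^n\circ T_t$ are tame for both maps. If $\xi$ is not locally constant, two of them have independent differentials at the good fixed point $0$. Corollary~\ref{cor_smooth} and Proposition~\ref{prop_boot} then show that $h^{\pm1}$ are uniformly smooth along unstable leaves. By the two facts recalled in Section~\ref{sec_implies}, $h$ is a $C^\infty$ diffeomorphism, a contradiction.
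\end{proof}

\subsection{Comparison of the derivative cocycles}

\begin{lemma}
Some periodic point has two distinct unstable exponents.
\end{lemma}

\begin{proof}
Suppose not. Kalinin and Sadovskaya \cite[Theorems 3.9 and 3.10]{KS2} proved that a H\"older cocycle over a transitive Anosov diffeomorphism, with a single exponent at each periodic point, has a H\"older invariant flag with H\"older invariant conformal structures on the quotients. They also proved that its quasiconformal distortion grows at most polynomially. Thus $Df$ preserves a H\"older line field or a H\"older conformal structure on $E^u$.

The map $DT_{\sigma^nt}$ preserves this structure up to an exponentially small error. Conjugation by $Df^n$ increases the error only polynomially, so $DT_t$ preserves it exactly. The normal coordinates at $0$ linearize $f$, and the same argument with backward iterates shows that the structure is constant in these coordinates.

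If the structure is a line field, a linear function $\xi$ with this kernel contradicts Lemma~\ref{lem_span}. So it is a conformal structure. The non-zero elements of $\Gamma$ then act in normal coordinates as conformal automorphisms of the plane without fixed points, that is, as translations. By density of $\Gamma$, the coordinate map $V\to\R^2$ is additive, hence linear. This holds for both $f_1$ and $f_2$. So linear functions on $V$ are matching, contrary to Corollary~\ref{cor_nm}.
\end{proof}

Pass to an iterate so that this point $p$ is fixed, with unstable eigenvalues $1<\lambda_1<\lambda_2$. In normal coordinates,
$$f(x,y)=(\lambda_1x,\ \lambda_2y+bx^j),$$
where $j\ge2$, and $b=0$ unless $\lambda_2=\lambda_1^j$. We call $x$ the \emph{slow coordinate} at $p$, and write $x_i$ for the slow coordinate of $f_i$. The ratio $\Omega/(dx\wedge dy)$ is continuous and $f$-invariant on $W^u(p)$, hence constant.

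The idea of recovering a cocycle from traces along orbits that shadow homoclinic loops appears in \cite{CeL}, and is used for fiber bunched cocycles in \cite{MP}. The following version needs only the stable holonomy.

\begin{proposition}\label{prop_coc}
There are H\"older subbundles $F_i\subset E^u_{f_i}$, both of rank $1$ or both of rank $2$, invariant under $Df$ and all $DT_t$. There is also a H\"older isomorphism $\cC\colon F_1\to F_2$ which commutes with these maps and satisfies $dx_2\circ\cC=dx_1|_{F_1}$ on $W^u(p)$.
\end{proposition}

\begin{proof}
Let $t$ be a return time, so that $T_t$ is the translation by some $v\in\Gamma$. The map $T_{-t}\circ f^n$ of $W^u(p)$ fixes the point $z_n=p+(L^n-1)^{-1}v$. The $C^1$ map $T_{t/(1-\sigma^n)}$ conjugates it to $f^n$ on the unstable leaf of a periodic point. So the trace of $DT_{-t}(z_n+v)\,Df^n(z_n)$ is the same for $f_1$ and $f_2$.

Since $z_n\to p$ exponentially, the normal form gives $\lambda_2^{-n}Df^n(z_n)\to\operatorname{diag}(0,1)$. Hence the lower right entry of $DT_{-t}(p+v)=DT_t(p)^{-1}$ is the same for the two maps. This matrix has determinant one, so
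\begin{equation}\label{eq_trace}
\frac{\partial(x_1\circ T_t)}{\partial x_1}(p)=\frac{\partial(x_2\circ T_t)}{\partial x_2}(p).
\end{equation}

For $z\in\T^3$, let $N(z)$ be the space of pairs $(w_1,w_2)\in E^u_{f_1}(z)\oplus E^u_{f_2}(z)$ such that
$$d(x_1\circ T_t)(w_1)=d(x_2\circ T_t)(w_2)\quad\text{whenever }T_tz\in W^u(p).$$
This family is invariant under all $DT_t$. It is invariant under $Df$ because $x_i\circ f=\lambda_1x_i$ for both $i$. Its dimension is upper semicontinuous along unstable leaves, hence constant by minimality. So $N$ is a H\"older bundle. It is non-zero by \eqref{eq_trace}, and it projects injectively to each summand by Lemma~\ref{lem_span}. Thus $N$ is the graph of the required isomorphism.
\end{proof}

\subsection{Case I: the bundles $F_i$ have rank one}
This case borrows from \cite{GG} and \cite{GS}, although we have no dominated splitting. We use the following theorem from \cite{LT}: a H\"older function with non-negative sums over all periodic orbits is cohomologous to a non-negative H\"older function.

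Give $F_2$ the norm that makes $\cC$ an isometry. Then $a_n=\|Df^n|_F\|$ is the same function for both maps. Let $\chi_F(q)$ denote the exponent along $F$ at a periodic point $q$.

\smallskip\noindent\emph{Step 1: $F$ is never the fast direction.}
Suppose that $\chi_F(q)>\frac12\log\mu$. Backward iteration shows that the slow coordinate $x$ at $q$ satisfies $dx|_F=0$ on $W^u(q)$. Since $F$ is invariant, this contradicts Lemma~\ref{lem_span}. So $\chi_F\le\frac12\log\mu$, and $a_n\le C\mu^{n/2}$ by \cite{LT}.

With respect to $F$, the map $Df^n$ is triangular, with diagonal entries $a_n$ and $a_n'\asymp\mu^n/a_n$. As $a_l\le Ca_l'$ for all $l$, the off-diagonal entry is a sum of $n$ terms of size $O(a_n')$. Therefore
\begin{equation}\label{eq_inv}
\|(Df^n(z))^{-1}\|\le Cn/a_n(z),\qquad n\ge1 .
\end{equation}
If $\chi_F(q)<\frac12\log\mu$, as is the case for $q=p$, then $dx$ does not vanish on $F(q)$. For a unit vector $w\in F(\zeta)$ with $\zeta\in W^u(q)$, backward iteration gives
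\begin{equation}\label{eq_dens}
|dx(w)|=c\,\delta_q(\zeta),\qquad\text{where}\quad \delta_z(\zeta)=\prod_{n\ge1}\frac{a_1(f^{-n}z)}{a_1(f^{-n}\zeta)}
\end{equation}
and $c>0$ is a constant.

\smallskip\noindent\emph{Step 2: the integral curves of $F$ are straight lines.}
Orient $F$ on $W^u(p)$ by $dx$. Translations by $\Gamma$ preserve $F$, so translations by $2\Gamma$ preserve its orientation. Take any positively oriented integral arc $\gamma$, from $z$ to $z+v$. Then $v\ne0$, and $x(\zeta+v)\ge x(\zeta)$ for $\zeta\in z+2\Gamma$, hence for all $\zeta\in W^u(p)$. The same inequality holds for each $L^{-n}v$.

If $L|_V$ had non-real eigenvalues, these vectors would generate a dense subsemigroup of $V$, and $x$ would be constant. So $L|_V$ has real eigenvalues $\ell_1<\mu^{1/2}<\ell_2$. Let $V_1$ be the eigenline of $\ell_1$. Since
$$|L^nv|\le C\bigl(1+\operatorname{length}f^n(\gamma)\bigr)\le C\mu^{n/2},$$
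we have $v\in V_1$. By Peano's theorem and $T$-invariance, the lines $z+V_1$ are exactly the integral curves of $F_i$, for $i=1,2$.

\smallskip\noindent\emph{Step 3: the slow coordinates are proportional along these lines.}
For a segment $I\subset z+V_1$, let $|I|_i$ be the integral of $\delta_z$ over $I$ with respect to arc length for $f_i$. The ratio $R(I)=|I|_2/|I|_1$ does not depend on $z$. It is continuous in $I$ and satisfies $R(LI)=R(I)$, so it attains its maximum.

When $I$ is subdivided, $R(I)$ is a weighted mean of the values of $R$ on the pieces. So the maximum is also attained on all subsegments of a maximizing segment and of its iterates. These are dense among all segments, by minimality. Hence $R$ is constant.

Now let $\chi_F(q)<\frac12\log\mu$, and let $x_1$, $x_2$ be the slow coordinates at $q$. By \eqref{eq_dens}, there is $c\ne0$ such that $u=x_2-cx_1$ is constant on every line in $W^u(q)$ parallel to $V_1$.

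\smallskip\noindent\emph{Step 4: the exponent $\chi_F$ equals $\log\ell_1$.}
By Corollary~\ref{cor_nm}, $u(q+v)\ne0$ for some $v\in V$. Fix a segment $I\subset q+V_1$, and let $n$ be an even multiple of the period of $q$. For $z\in I$, by \eqref{eq_inv} and bounded distortion,
$$e^{-n\chi_F(q)}|u(q+v)|=|u(z+L^{-n}v)-u(z)|\le Cn/a_n(z).$$
So the length of $f^n(I)$ is at most $Cne^{n\chi_F(q)}$. This length is comparable to $\ell_1^n$, and therefore $\chi_F(q)\ge\log\ell_1$. The same bound holds trivially when $\chi_F(q)=\frac12\log\mu$.

By \cite{LT} there is a continuous norm on $F_1$ for which $a_1\ge\ell_1$ everywhere. Suppose that the inequality is strict somewhere. By minimality, $f_1$ then stretches all sufficiently long segments by a fixed factor larger than $\ell_1$. This is impossible, since the length of $f_1^n(I)$ is comparable to $\ell_1^n$. So $a_1\equiv\ell_1$, which contradicts Lemma~\ref{lem_lin}. This rules out Case~I.

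\subsection{Case II: the bundles $F_i$ have rank two}
Identify the two unstable bundles by $\cC$, and call the result $E$. The maps $Df$ and $DT_t$ are then the same for $f_1$ and $f_2$. By transitivity the two area forms are proportional, so we may take them equal. Call a 1-form on an open subset of a leaf \emph{matching} if it is smooth for both maps. Corollary~\ref{cor_nm} gives:
\begin{itemize}
\item[($**$)] If $\omega$ and $\omega'$ are matching, then $\omega\wedge\omega'/\Omega$ is locally constant. Where this function vanishes and $\omega\neq0$, the form $\omega'$ is a locally constant multiple of $\omega$.
\end{itemize}
The cocycle need not be fiber bunched. Nevertheless we will use ($**$) to construct unstable holonomies for it, and affine structures on the leaves.

\smallskip\noindent\emph{Step 1: parallel transport on $W^u(p)$.}
For a return time $t$, the function $g=x_i\circ T_t$ is tame for $f_i$. By Proposition~\ref{prop_coc}, the form $dg$ does not depend on $i$. By \eqref{eq_inc} and \eqref{eq_const},
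$$\|\cU^n(g-g_n)\|_{C^1(B(p))}\le C\sum_{j\ge n}(\theta\mu)^{j-n}\mu^{-j}e^{\eps j}=O(\mu^{-n}e^{\eps n}).$$
So the proof of Lemma~\ref{lem_exp} gives $Q_i\in\cP_i$ such that $dg-dQ_i$ is negligible. By ($*$), applied to $d\cP_1+d\cP_2$, we have $dQ_1=dQ_2$. This is a matching form on $W^u(p)$. It is exact for both maps and equals $dg$ at $p$.

By Lemma~\ref{lem_span} we can find two such forms, $\omega$ and $\omega'$, which are independent at $p$. By ($**$) we may normalize them so that $\omega\wedge\omega'=\Omega$, and every matching form on $W^u(p)$ is a constant linear combination of them. In particular their span is $f$-invariant.

For $z,\zeta\in W^u(p)$, let $P(z,\zeta)\colon E(\zeta)\to E(z)$ be the linear map which preserves $\omega$ and $\omega'$. These maps preserve $\Omega$, commute with $Df$, and satisfy $P(z,\zeta)P(\zeta,\zeta')=P(z,\zeta')$.

\smallskip\noindent\emph{Step 2: $P$ is uniformly smooth on the plaques of $W^u(p)$, for both maps.}
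Put $\cK(z,\zeta)=\omega(z)\otimes\omega'(\zeta)-\omega'(z)\otimes\omega(\zeta)$. Then
$$\cK(z,\zeta)(w,w')=\Omega(w,P(z,\zeta)w'),\qquad (f\times f)^*\cK=\mu\cK .$$
Let $A_n$ be the maximum of $\|\cK\|$ over $B(o)\times B(o)$ and over $o\in p+L^nB$. This sequence is non-decreasing. By \eqref{eq_LY} and induction on $n$, the $C^k$ norm of $\cK$ on $(o+B^+)^2$ is at most $C_kA_n$ for these $o$, in both smooth structures. So it suffices to show that $A_n$ is bounded.

Suppose that $A_n\to\infty$, and let $o_n$ realize the maximum. Pass to a subsequence such that $o_n\to o$ in $\T^3$ and such that, for every $j\ge0$, the restriction of $\cK/A_n$ to $B(f^{-j}o_n)^2$ converges to a tensor $R_j$ on $B(f^{-j}o)^2$. The tensors $R_j$ are smooth for both maps, with $C^k$ bounds independent of $j$. They vanish on the diagonal, and
$$0\ne R_0=\mu^j(f^{-j}\times f^{-j})^*R_j .$$

We claim that $R_j(z,\cdot)$ vanishes near $z$, for every interior point $z$. We may assume that $R_j(z,\cdot)\not\equiv0$. Freezing the second point and the second vector then gives a matching form which is non-zero at $z$. On the other hand, for each $w\in E(z)$ the matching form $R_j(z,\cdot)(w,\cdot)$ vanishes at $z$. By ($**$) it vanishes near $z$, as claimed.

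Taylor's formula now gives $\|R_j\|\le C_k\theta^{jk}$ on $B_j(f^{-j}o)^2$, for every $k$ and all large $j$. Hence $\|R_0\|\le C_k\mu^j\theta^{jk}$. For large $k$ this tends to $0$ as $j\to\infty$, a contradiction.

\smallskip\noindent\emph{Step 3: $P$ almost commutes with the stable holonomy.}
For a return time $t$ with $|t|\le t_0$, and for $z,\zeta\in W^u(p)$, put
$$\Theta_{z,t}(\zeta)=P(T_tz,T_t\zeta)\,DT_t(\zeta)\,P(\zeta,z)-DT_t(z).$$
This is a version of the quadrilateral holonomy of \cite{MP}. As a function of $\zeta$ it takes values in a fixed vector space, vanishes at $z$, and is the same for both maps. We claim that
\begin{equation}\label{eq_flat}
\|\Theta_{z,t}\|_{C^0(B(z))}\le C_\beta|t|^\beta\qquad\text{for all }\beta\in(0,1).
\end{equation}

For either map, define $\hat\Theta_{z,t}$ by replacing $T_t\zeta$ and $DT_t(\zeta)$ with $\pi_t\zeta$ and $D\pi_t(\zeta)$. By Step 2, these functions are uniformly smooth on balls of any fixed radius about $z$. By \eqref{eq_hol}, they differ from $\Theta_{z,t}$ by $O(|t|^{\beta'})$ for every $\beta'<1$. We have the identity
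$$\Theta_{fz,\sigma t}=Df(T_tz)\,(\Theta_{z,t}\circ f^{-1})\,Df(z)^{-1}.$$
By \eqref{eq_int}, it holds for $\hat\Theta$ with an error $O(|t|^\beta)$ in every $C^k$ norm. So, for large $k$, \eqref{eq_LY} shows that $b(z,t)=|t|^{-\beta}\|\hat\Theta_{z,t}\|_{C^k(z+B^+)}$ satisfies
$$b(fz,\sigma t)\le\tfrac12b(z,t)+C_k\bigl(1+|t|^{-\beta}\|\Theta_{z,t}\|_{C^0(B(z))}\bigr).$$

Let $A'_n$ be the supremum of $|t|^{-\beta}\|\Theta_{z,t}\|_{C^0(B(z))}$ over $z\in W^u(p)$ and return times with $\mu^{-n}t_0\le|t|\le t_0$. It is finite by Step 2. By induction, $b\le C_k(1+A'_n)$ on this range. Suppose that $A'_n\to\infty$, and choose $(z_n,t_n)$ realizing at least half the supremum. Then a subsequence of $\Theta_{z_n,t_n}/(A'_n|t_n|^\beta)$ converges uniformly to a non-zero function on a plaque. The limit vanishes at the center of the plaque and is smooth for both maps. This contradicts Corollary~\ref{cor_nm} and proves \eqref{eq_flat}.

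\smallskip\noindent\emph{Step 4: a pencil of developing maps.}
Two points of $W^u(p)$ which are close in $\T^3$ differ by a short translation in $V$ followed by $T_t$, for a small return time $t$. By Steps 2 and 3, the map $(z,v)\mapsto P(z,z+v)$ is thus uniformly continuous on $W^u(p)\times B$ for the metric of $\T^3$. It extends continuously to $\T^3\times V$. Define
$$\Phi^i_z(v)=\int_z^{z+v}P(z,\zeta)\,d\zeta\ \in E(z),$$
where the integral is taken along a path in $W^u(z)$ which is smooth for $f_i$. The integrand is exact on $W^u(p)$ by Step 1, hence on every leaf by continuity. So $\Phi^i_z(v)$ is well defined and continuous in $(z,v)$.

For $(a,b)$ in the unit circle $S^1$, put $\Psi_z=a\Phi^1_z+b\Phi^2_z$. Then:
\begin{enumerate}
\item[(i)] $\Psi_{Lz}(Lv)=Df(z)\Psi_z(v)$;
\item[(ii)] $\Psi_z(v+v')=\Psi_z(v)+P(z,z+v)\Psi_{z+v}(v')$;
\item[(iii)] $\|\Psi_{T_tz}(v)-DT_t(z)\Psi_z(v)\|\le C_\beta|t|^\beta$ for $v\in B$, $|t|\le t_0$ and $\beta<1$.
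\end{enumerate}
The last property is obtained by integrating \eqref{eq_flat}, which extends to balls of any fixed radius by the composition rule for $P$.

Let $\mathcal I\subset S^1$ be the set of parameters for which all $\Psi_z$ are injective. By (i) and (ii), this means that $\Psi_z(v)\ne0$ on the compact set $\T^3\times\overline{B\setminus L^{-1}B}$. So $\mathcal I$ is open. It contains $(1,0)$, because the maps $\Phi^1_z$ are uniformly $C^1$ for $f_1$, with derivative the identity at $0$.

For a parameter in $\mathcal I$, the norm of $\Psi_z$ on $\partial B$ is bounded below. By invariance of domain, $\Psi_z(B)$ contains a ball about $0$ of radius independent of $z$. By (i), each $\Psi_z$ is then a homeomorphism from $V$ onto $E(z)$.

\smallskip\noindent\emph{Step 5: $\mathcal I=S^1$.}
Otherwise fix a boundary parameter of $\mathcal I$. Then $\Psi_z(v)=0$ for some $z$ and some $v\ne0$, while $\Psi_z$ is a locally uniform limit of homeomorphisms $\Psi^{(j)}\colon V\to E(z)$. The preimage under $\Psi^{(j)}$ of the segment $[0,\Psi^{(j)}(v)]$ is an arc from $0$ to $v$. Stop this arc when it first reaches norm $|v|$, and take a Hausdorff limit. We obtain a continuum $Z\ni0$, not a single point, on which $\Psi_z=0$.

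We claim that $\Psi_{T_tz}=0$ on $Z$ for every $t$. Let $v,v'\in Z$ with $v'-v\in L^{-n}B$. By (ii) and (i), $\Psi_{L^n(z+v)}(L^n(v'-v))=0$. Apply (iii) with time $\sigma^nt$, and then go back using (i) and (ii). For large $n$ this gives
$$\|\Psi_{T_tz}(v')-\Psi_{T_tz}(v)\|\le C\theta^n\mu^{-\beta n}.$$
The set $Z$ is covered by $O(\mu^n)$ translates of $\frac12L^{-n}B$. Choosing $\beta$ with $\theta\mu^{1-\beta}<1$, we see that the connected set $\Psi_{T_tz}(Z)$ has zero one-dimensional Hausdorff measure. So it is $\{0\}$, as claimed.

By minimality, $Z$ lies in $V_0=\{v:\Psi_z(v)=0\text{ for all }z\}$. By (i) and (ii) this is a closed $L$-invariant subgroup, so it is a line or all of $V$. If $V_0=V$, then $\Phi^1_p$ and $\Phi^2_p$ are proportional and their components are matching. This contradicts Corollary~\ref{cor_nm}.

So $V_0$ is a line. Take an eigenvector $v_1\in V\setminus V_0$, with $Lv_1=\lambda v_1$. The group $V$ acts on continuous sections of $E$ by $(v\cdot Y)(z)=P(z,z+v)Y(z+v)$. Let $\cS$ be the space of sections fixed by $V_0$. It is $V$-invariant. By minimality of $V_0$, a non-zero element of $\cS$ has no zeros, so $\dim\cS\le2$.

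By (ii), the sections $Y_r(z)=\Psi_z(rv_1)$ belong to $\cS$ and satisfy $Y_{r+r'}=Y_r+(rv_1)\cdot Y_{r'}$. Thus $Y_r$ is a non-constant orbit of a continuous one-parameter group of affine maps of $\cS$. So it is differentiable in $r$, and its derivative $Y$ at $r=0$ is non-zero. By (i), $Df(z)Y(z)=\lambda Y(fz)$. This contradicts Lemma~\ref{lem_lin}. Hence $\mathcal I=S^1$.

\smallskip\noindent\emph{Step 6: the Monge--Amp\`ere equation.}
Fix a parameter, and use the homeomorphism $\Psi_z$ to pull back the area $|\Omega(z)|$ from $E(z)$ to $W^u(z)$. By (ii), the resulting measure depends only on the leaf. These measures vary continuously and are uniformly bounded on plaques. By (i), they give mass $O(\mu^{-n})$ to every cylinder $B_n(z)$. So they have bounded densities with respect to Lebesgue measure on $V$. By (i) again, the densities define an $L$-invariant function on $\T^3$, which is almost everywhere constant by ergodicity. By continuity, the measure is the same multiple of Lebesgue measure on every leaf.

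Identify $E(p)$ with $\R^2$, and let $g=\Phi^2_p\circ(\Phi^1_p)^{-1}$. We have shown that, for every $(a,b)\ne0$, the map $a\operatorname{id}+bg$ is a homeomorphism of $\R^2$ which multiplies area by a positive constant. (A pencil of this kind also appears in Kirchheim's work on the Monge--Amp\`ere equation \cite{Ki}.)

Let $\eta\in C_c^\infty(\R^2)$ have zero integral. Then $\int\eta(w+rg(w))\,dw=0$ for all $r$. For $|r|\le1$ the integrands have a common compact support, because the inverse homeomorphisms depend continuously on $r$. Differentiating at $r=0$ gives $\int\nabla\eta\cdot g=0$. So the distributional divergence of $g$ is a constant, say $2c$. Hence there is a $C^1$ function $u$ such that $g-c\operatorname{id}$ is $\nabla u$ rotated by a right angle.

Since all maps of the pencil are injective, the vectors $w-w'$ and $g(w)-g(w')$ are independent whenever $w\ne w'$. Equivalently,
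$$\langle\nabla u(w)-\nabla u(w'),\,w-w'\rangle\ne0 .$$
By connectedness this expression has constant sign, so $u$ or $-u$ is convex. Its gradient multiplies area by a positive constant. That is, it is an entire Alexandrov solution of $\det D^2u=\text{const}>0$. By J\"orgens' theorem, in its form for generalized solutions (see \cite{CL} or \cite[Chapter 4]{Gu}), every such solution is a quadratic polynomial.

Therefore $g$ is linear, and the components of $\Phi^1_p$ are matching functions. This contradicts Corollary~\ref{cor_nm}. So Case~II is also impossible, and Theorem~\ref{thm_3} is proved. \qed

\end{document}
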